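# Conformal blocks of W-algebras and differential operators on moduli of bundles

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper identifies two vector spaces attached to a smooth projective complex curve $X$ of genus $g\ge2$ and a simple, simply connected, simply laced group $G$.

The first belongs to conformal field theory. A vertex algebra $W$ has a space of coinvariants $H_X(W)$, whose dual is the space of *conformal blocks* (4.1). We consider the principal W-algebras of $\mathfrak g=\operatorname{Lie}G$ and their *minimal models*. For $G=SL_2$ these are the Virasoro algebra and its minimal models. Let $V^k$ be the vacuum module of level $k\in\mathbf C$ of the affine algebra $\widehat{\mathfrak g}$, let $L_1$ be the basic representation, and put
$$W(k)=(L_1\otimes V^k)^{\mathfrak g[[z]]}.$$
Let $h$ be the Coxeter number. If $k+h\notin\mathbf Q_{\le0}$, then $W(k)$ is the universal principal W-algebra of level $\ell$, where $\ell+h=(k+h)/(k+h+1)$ ([A-C-L], extending [G-K-O]).

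The second space is geometric. Let $\mathcal M$ be the moduli stack of $G$-bundles on $X$ and $\mathcal L$ the positive generator of its Picard group. The space $\Theta=H^0(\mathcal M,\mathcal L)$ has dimension $|Z|^g$, where $Z$ is the centre of $G$. For every complex $k$ there is a sheaf $\mathcal D_k$ of differential operators on $\mathcal L^k$. The sections of finite order of $\mathcal L\otimes\mathcal D_k$ form the space $\operatorname{Diff}(\mathcal L^k,\mathcal L^{k+1})$. Let $B$ be the base of the Hitchin system.

**Theorem A.** *For every $k\in\mathbf C$ there is a canonical isomorphism*
$$\Theta\otimes H_X(W(k))\ \xrightarrow{\ \sim\ }\ \operatorname{Diff}(\mathcal L^k,\mathcal L^{k+1}).$$
*The graded space of symbols of these operators is $\Theta\otimes\mathbf C[B]$.*

The minimal models $W_{p,p+q}$ are indexed by coprime integers $p\ge h$ and $q\ge1$. For $k=-h+p/q$, the singular vector of $V^k$ defines a differential operator $\mathcal S:\mathcal L^k\to\mathcal L^k\otimes\mathcal E^*$, where $\mathcal E$ is a tautological vector bundle (5.1).

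**Theorem B.** *The space $\Theta\otimes H_X(W_{p,p+q})$ is canonically isomorphic to the quotient of $\operatorname{Diff}(\mathcal L^k,\mathcal L^{k+1})$ by the operators which factor through $\mathcal S$.*

For integrable representations of $\widehat{\mathfrak g}$, conformal blocks are generalized theta functions [B-L], [F1], [K-N-R]. Their algebraic theory now extends to rational vertex algebras [D-G-T], which leaves the problem of a geometric description. Two cases of a W-algebra have a classical one. Universal Virasoro coinvariants are twisted differential operators on the moduli space of curves [B-S]. At the critical level, Beilinson and Drinfeld [B-D] identify the coinvariants with $H^0(\mathcal M,\mathcal D_{-h})$.

At other levels $\mathcal D_k$ has only constant sections, although the quadratic Hitchin Hamiltonians survive as heat operators [H]. Cheltsov and Ross [C-R] recently used these, in rank two, to build operators which raise the level. Theorem A quantizes all the Hamiltonians at every level, and determines all the operators which raise the level by one.

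Statements of this kind are expected in physics. For positive integral $k$ they are suggested by the gauged WZW model [W]. In general they fit the proposal of Frenkel and Gaiotto [F-G] relating conformal blocks to morphisms of twisted D-modules. We know of no earlier proof.

The proof runs as follows. In §1 we resolve $\mathcal D_k$ by a Chevalley complex. In §2 we study the functor $R\mapsto(L_1\otimes R)^{G[[z]]}$, using a theorem of Fishel, Grojnowski and Teleman. The main step is §3, a vanishing theorem for the terms of the Chevalley complex. It shows that every global operator comes from a local invariant. We find the relations among these invariants in §4, and pass to minimal models in §5.

We treat only simply laced groups and curves without marked points. In Theorem B the quotient is formed on global operators; we make no assertion about sections of the quotient sheaf.

## 1. Differential operators on the moduli stack

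*The stacks $\mathcal M$ and $\widehat{\mathcal M}$*

(1.1) Fix a point $x\in X$ with a local coordinate $z$. Put $X^*=X\setminus x$, $\mathcal O=\mathbf C[[z]]$ and $\mathcal K=\mathbf C((z))$, and let $\omega$ be the canonical bundle of $X$. Let $p_1,\dots,p_r$ be homogeneous generators of $\mathbf C[\mathfrak g]^G$, of degrees $d_1,\dots,d_r$. Then $B=\bigoplus H^0(X,\omega^{d_i})$.

Let $\widehat{\mathcal M}$ be the scheme of $G$-bundles trivialized over $\operatorname{Spec}\mathcal O$. It is a $G(\mathcal O)$-torsor over $\mathcal M$. The group $G(\mathcal K)$ acts on it by regluing, without changing the bundle over $X^*$. Its central extension acts on the pull back of $\mathcal L$, and $\widehat{\mathfrak g}$ acts on local sections with level one ([B-L] for $SL_n$; [L-S], [T] in general).

All $G(\mathcal O)$-modules will be rational. Such a module $R$ defines a flat quasi-coherent sheaf $\mathcal E(R)$ on $\mathcal M$. We write $\mathcal E_y(R)$ when $x$ is replaced by another point $y$.

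(1.2) Let $\mathbb T$ be the tangent complex of $\mathcal M$, and $\mathcal M^0$ the open substack of bundles $P$ with $H^0(X,\operatorname{ad}P)=0$. We use the following known results.

a) One has $H^q(\mathcal M,\mathcal L)=0$ for $q>0$ [T], and $\dim\Theta=|Z|^g$ [F2].

b) The total cohomology of $\mathcal L\otimes\mathcal E(R)$ is finite-dimensional if $\dim R<\infty$ [T]. So is that of $\mathcal L\otimes\operatorname{Sym}^j\mathbb T$ for each $j$ [T-W].

c) The stack $T^*\mathcal M$ is a reduced local complete intersection of dimension $2\dim\mathcal M$, in which $T^*\mathcal M^0$ is dense. For general $P$ the Hitchin map $T_P^*\mathcal M\to B$ is finite and surjective ([B-D], §§1.1, 2.1, 2.10).

*Lemma* 1.3. — *Cohomology on $\mathcal M$ commutes with filtered direct limits of flat quasi-coherent sheaves.*

Given $q$, choose a quasi-compact open substack whose complement has codimension $>q+1$. A flat sheaf has no local cohomology in degrees below this codimension. Its $H^q$ can therefore be computed on the open substack, where the assertion is standard. ∎

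*The Chevalley complex*

(1.4) Let $\mathfrak a$ be the flat sheaf of Lie algebras on $\mathcal M$ with fibres $\mathfrak a_P=H^0(X^*,\operatorname{ad}P)$. Over $\widehat{\mathcal M}$ it is the sheaf of stabilizers for the action of $\mathfrak g(\mathcal K)$. The central extension splits over it, uniquely since $\mathfrak a_P$ is perfect.

Let $S=\bigoplus S^j$ be the symmetric algebra of $\mathfrak g(\mathcal K)/\mathfrak g(\mathcal O)$, that is, the ring of functions on $\mathfrak g(\mathcal O)\,dz$. The complex $\mathbb T$ is $\mathfrak a\to\mathcal E(S^1)$, in degrees $-1$ and $0$. Hence $\operatorname{Sym}^j\mathbb T$ is the Koszul complex
$$K_j:\qquad \Lambda^j\mathfrak a\to\Lambda^{j-1}\mathfrak a\otimes\mathcal E(S^1)\to\cdots\to\mathcal E(S^j).$$
By (1.2 c), it resolves the sheaf of functions of degree $j$ on $T^*\mathcal M$.

Let $R$ be a finite-dimensional $G(\mathcal O)$-module and $M=V^k(R)$ the induced $\widehat{\mathfrak g}$-module of level $k$. Thus $V^k(\mathbf C)=V^k$. The Poincaré–Birkhoff–Witt filtration $F_jM$ has graded module $S\otimes R$. The sheaf $\mathfrak a$ acts on $\mathcal E(M)$, and
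$$\mathcal E(M)/\mathfrak a\,\mathcal E(M)=\mathcal D_k\otimes\mathcal E(R)$$
([B-D], §1.2; [F-B], ch. 17–18). The image $\Delta_j$ of $\mathcal E(F_jM)$ consists of the operators of order $\le j$. By definition,
$$\operatorname{Diff}(\mathcal L^k\otimes\mathcal E(R)^*,\mathcal L^{k+1})=\bigcup_jH^0(\mathcal M,\mathcal L\otimes\Delta_j).$$

**Proposition 1.5.** — *The subcomplex*
$$Ch_j:\qquad\Lambda^j\mathfrak a\otimes\mathcal E(F_0M)\to\cdots\to\mathfrak a\otimes\mathcal E(F_{j-1}M)\to\mathcal E(F_jM)$$
*of the Chevalley complex is a resolution of $\Delta_j$. A section of $\mathcal L\otimes\Delta_j$ whose value in $\mathcal L_P\otimes M/\mathfrak a_PM$ is zero for all $P\in\mathcal M^0(\mathbf C)$ is zero.*

We have $Ch_j/Ch_{j-1}=K_j\otimes\mathcal E(R)$. By induction, $Ch_j$ is exact in negative degrees and $\mathcal H^0(Ch_{j-1})$ injects into $\mathcal H^0(Ch_j)$. Passing to the limit gives $\mathcal H^0(Ch_j)=\Delta_j$.

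The graded pieces of the order filtration are locally free on $\mathcal M^0$, so a section as in the statement vanishes there. Its symbol then vanishes on $T^*\mathcal M$ by (1.2 c). We conclude by induction on $j$. ∎

## 2. The coset functor

For a $G(\mathcal O)$-module $R$, put
$$C^a(R)=H^a\bigl(G(\mathcal O),L_1\otimes R\bigr),\qquad C(R)=C^0(R).$$
Thus $W(k)=C(V^k)$.

Let $B_x=\bigoplus\mathcal O\,dz^{d_i}$. The invariant ring $S^{G(\mathcal O)}$ is the polynomial ring $\mathbf C[B_x]$, generated by the Taylor coefficients of the $p_i(\varphi)$ for $\varphi\in\mathfrak g(\mathcal O)\,dz$ ([B-D], §2.4).

**Theorem 2.1** ([F-G-T], part III). — *One has $C^a(S)=0$ for $a>0$, and $C(S)=1\otimes\mathbf C[B_x]$, where $1\in L_1$ is the vacuum vector.*

The vanishing is the positive level vanishing theorem of [F-G-T]. We recall why the second assertion holds. An invariant is an equivariant polynomial map $\mathfrak g(\mathcal O)\,dz\to L_1$. Let $\mathfrak t$ be a Cartan subalgebra. The value of the map at a point of $\mathfrak t(\mathcal O)\,dz$ is killed by $\mathfrak t(\mathcal O)$, so it is a multiple of $1$ by the Frenkel–Kac construction. The conjugates of such points include the dense set where $\varphi(0)$ is regular semisimple. Hence the map takes its values in $\mathbf C\cdot1$. ∎

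Put $F_jW(k)=C(F_jV^k)$. Induction on $j$ gives:

**Corollary 2.2.** — *For every $k$ one has $C^a(F_jV^k)=0$ for $a>0$, and $\operatorname{gr}W(k)=\mathbf C[B_x]$.* ∎

For other modules we need a restriction on the level.

**Proposition 2.3.** — *Assume $k+h+1\notin\mathbf Q_{\le0}$. Then $C^a(M)=0$ for every $a>0$ and every $(\widehat{\mathfrak g},G(\mathcal O))$-module $M$ of level $k$. In particular $C$ is exact on these modules.*

Let $N$ be a $(\widehat{\mathfrak g},G(\mathcal O))$-module of level $k+1$. It is a union of quotients of modules with finite filtrations by Weyl modules. So the Sugawara operator $L_0$ is locally finite on $N$, with eigenvalues
$$\frac{(\lambda,\lambda+2\rho)}{2(k+h+1)}+n,\qquad\lambda\text{ dominant},\quad n\in\mathbf Z_{\ge0}.$$
Such a number is an integer $\le0$ only if $\lambda=0$ and $n=0$. It follows that $z\mathfrak g(\mathcal O)$ and $\mathfrak g$ kill the generalized kernel of $L_0$. Conversely, $L_0$ kills $N^{G(\mathcal O)}$. Therefore the functor $N\mapsto N^{G(\mathcal O)}$ is exact.

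Restriction to $G(\mathcal O)$ has an exact left adjoint, namely induction, so it preserves injective objects. Computing with an injective resolution of $N$, we get $H^a(G(\mathcal O),N)=0$ for $a>0$. Now take $N=L_1\otimes M$. ∎

## 3. The vanishing theorem

*Inserting a module at a point*

(3.1) Call a flat quasi-coherent sheaf $\mathcal F$ on $\mathcal M$ *outer at $x$* if the action of $G(\mathcal O)$ on its pull back to $\widehat{\mathcal M}$ extends to $G(\mathcal K)$, with $Z$ acting trivially. The sheaves $\Lambda^i\mathfrak a$ are outer at $x$. So are tensor products of sheaves $\mathcal E_y(R)$, with $y\ne x$ and $Z$ acting trivially on $R$. The next lemma follows the method of [T].

*Lemma* 3.1. — *If $\mathcal F$ is outer at $x$, there is a spectral sequence, functorial in $R$,*
$$E_2^{ab}=C^a(R)\otimes H^b(\mathcal M,\mathcal L\otimes\mathcal F)\ \Longrightarrow\ H^{a+b}(\mathcal M,\mathcal L\otimes\mathcal F\otimes\mathcal E(R)).$$

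Put $\widehat H^b=H^b(\widehat{\mathcal M},\mathcal L\otimes\mathcal F)$. Since $\widehat{\mathcal M}\to\mathcal M$ is affine,
$$\widehat H^b=H^b\bigl(\mathcal M,\mathcal L\otimes\mathcal F\otimes\mathcal E(\mathbf C[G(\mathcal O)])\bigr).$$
By lemma 1.3 this is a rational $G(\mathcal O)$-module. It also carries compatible actions of $\widehat{\mathfrak g}$, with level one, and of the central extension of $G(\mathcal K)$.

Every root vector $e_\alpha z^n$ is conjugate to one with $n>0$, so it acts locally nilpotently. Thus $\widehat H^b$ is smooth and integrable, and is a direct sum of irreducible highest weight modules ([D-L-M], thm. 3.7). As $G$ is simply laced, the only such module of level one on which $Z$ acts trivially is $L_1$. Now $Z$ acts trivially on $\widehat{\mathcal M}$, on $\mathcal L$ and on $\mathcal F$. Hence $\widehat H^b=N^b\otimes L_1$ for some vector space $N^b$.

Resolve $R$ by direct sums of copies of $\mathbf C[G(\mathcal O)]$ and use lemma 1.3 again. We obtain the descent spectral sequence, with
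$$E_2^{ab}=H^a(G(\mathcal O),\widehat H^b\otimes R)=C^a(R)\otimes N^b.$$
For $R=\mathbf C=S^0$, theorem 2.1 shows that $N^b=H^b(\mathcal M,\mathcal L\otimes\mathcal F)$. ∎

Taking $\mathcal F$ trivial and using (1.2 a), we get
$$H^a(\mathcal M,\mathcal L\otimes\mathcal E(R))=\Theta\otimes C^a(R).\tag{3.2}$$

Let $R$ be finite-dimensional. By (1.2 b) and (3.2) there is a largest $a$ with $C^a(R)\ne0$. Denote it by $t(R)$, with $t(R)=-\infty$ if all these groups vanish. The corner term of a bounded spectral sequence survives, so repeated use of the lemma gives:

**Corollary 3.3.** — *Let $y_1,\dots,y_m$ be distinct points of $X$, and $R_1,\dots,R_m$ finite-dimensional $G(\mathcal O)$-modules on which $Z$ acts trivially. The top degree of the cohomology of $\mathcal L\otimes\bigotimes\mathcal E_{y_s}(R_s)$ is $\sum t(R_s)$. In particular it does not depend on the points.* ∎

*The exterior powers of $\mathfrak a$*

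**Proposition 3.4.** — *One has $H^q(\mathcal M,\mathcal L\otimes\Lambda^j\mathfrak a)=0$ for $q\ge j\ge1$.*

Write $N_j^q$ for this group. We use induction on $j$.

We first show that $\bigoplus_{q\ge j}N_j^q$ is finite-dimensional. Let $K'\subset K_j$ be the subcomplex formed by the terms $\Lambda^i\mathfrak a\otimes\mathcal E(S^{j-i})$ with $i<j$. By lemma 3.1 and theorem 2.1,
$$H^q\bigl(\mathcal L\otimes\Lambda^i\mathfrak a\otimes\mathcal E(S^{j-i})\bigr)=N_i^q\otimes C(S^{j-i}).$$
This vanishes for $q>i$, by the induction hypothesis or by (1.2 a). Hence $\mathbb H^m(\mathcal L\otimes K')=0$ for $m>0$. Since $K_j/K'=\Lambda^j\mathfrak a[j]$, the map
$$\mathbb H^m(\mathcal L\otimes\operatorname{Sym}^j\mathbb T)\longrightarrow N_j^{m+j}$$
is onto for $m\ge0$. The claim follows from (1.2 b).

We now let the points move. Let $A_j$ be the ring of functions on the symmetric product $\operatorname{Sym}^jX^*$, a smooth affine variety. The sheaf $\Lambda^j\mathfrak a$ consists of the anti-invariant sections of $(\operatorname{ad}P)^{\boxtimes j}$ over $(X^*)^j$. It is therefore a flat $A_j$-module.

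Let $D=\sum a_sy_s$ be a point of $\operatorname{Sym}^jX^*$, with the $y_s$ distinct, and let $\mathbf C_D$ be its residue field. Then
$$\Lambda^j\mathfrak a\otimes_{A_j}\mathbf C_D\cong\bigotimes_s\mathcal E_{y_s}(R_{a_s}).$$
Here $R_a$ is the space of anti-invariants in $\mathfrak g^{\otimes a}\otimes\mathbf C[t_1,\dots,t_a]/I$, where $I$ is generated by the symmetric polynomials without constant term. An element $\gamma\in G(\mathcal O)$ acts on $R_a$ by $\bigotimes_m\operatorname{Ad}\gamma(t_m)$. This module is finite-dimensional and depends only on $a$.

Suppose that $N_j^q\ne0$ for some $q\ge j$, and take $q$ maximal. The $A_j$-module $\mathbf C_D$ has a finite resolution by finitely generated projective modules. So derived tensor product with $\mathbf C_D$ commutes with $R\Gamma(\mathcal M,-)$. It follows that $\mathcal L\otimes\bigotimes\mathcal E_{y_s}(R_{a_s})$ has no cohomology above degree $q$, and that its $H^q$ is $N_j^q\otimes_{A_j}\mathbf C_D$.

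By corollary 3.3, the point $D$ lies in the support of $N_j^q$ if and only if $\sum t(R_{a_s})=q$. This condition involves only the multiplicities $a_s$. The support is nonempty, so it is infinite. This contradicts the finite-dimensionality of $N_j^q$. ∎

*Lifting global operators*

(3.5) Let $M=V^k(R)$ with $\dim R<\infty$. By (3.2), the projections $\mathcal E(F_jM)\to\Delta_j$ define a map
$$\Phi_M:\ \Theta\otimes C(M)\longrightarrow\operatorname{Diff}(\mathcal L^k\otimes\mathcal E(R)^*,\mathcal L^{k+1}).$$
It is functorial for homomorphisms of induced modules.

**Proposition 3.5.** — a) *For every $k$, the map $\Phi_{V^k}$ sends $\Theta\otimes F_jW(k)$ onto the space of operators of order $\le j$.*

b) *If $k+h+1\notin\mathbf Q_{\le0}$, then $\Phi_M$ is surjective for every $R$.*

Let $Q_{j,m}$ be the subquotient of $Ch_j$ formed by the terms $\Lambda^i\mathfrak a\otimes\mathcal E(F_{j-i}M)$ with $1\le i\le m$. Proposition 1.5 gives an exact sequence
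$$\Theta\otimes C(F_jM)\to H^0(\mathcal L\otimes\Delta_j)\to\mathbb H^0(\mathcal L\otimes Q_{j,j}).$$
The group $\mathbb H^0(\mathcal L\otimes Q_{j,m})$ has a finite filtration whose pieces are subquotients of
$$H^i\bigl(\mathcal L\otimes\Lambda^i\mathfrak a\otimes\mathcal E(F_{j-i}M)\bigr),\qquad1\le i\le m.$$
In case a) these groups vanish, by corollary 2.2, lemma 3.1 and proposition 3.4.

In case b), their limit over $j$ is $H^i(\mathcal L\otimes\Lambda^i\mathfrak a\otimes\mathcal E(M))$, by lemma 1.3. This vanishes by proposition 2.3, lemma 3.1 and proposition 3.4. So $\varinjlim_j\mathbb H^0(\mathcal L\otimes Q_{j,m})=0$ for each fixed $m$. The obstruction to lifting an operator of order $m$ therefore dies in $\mathbb H^0(\mathcal L\otimes Q_{j,m})$ for some $j\ge m$. It then dies in $\mathbb H^0(\mathcal L\otimes Q_{j,j})$ as well, and the operator lifts. ∎

The vanishing $H^{>0}(\mathcal L\otimes\operatorname{Sym}\mathbb T)=0$, which also follows from proposition 3.4, is known [F-T]. The use of proposition 3.4 is that it allows arbitrary $R$.

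## 4. The universal W-algebra

(4.1) We recall the definition of coinvariants ([F-B], ch. 6 and 9). Let $W=\bigoplus W_m$ be a graded vertex algebra with a compatible action of changes of coordinate. It defines a bundle $\mathcal W$ on $X$, filtered by weight, with graded pieces $W_m\otimes\omega^{-m}$. A section of $\mathcal W\otimes\omega$ over $X^*$, written $\sum f_a(z)\,w_a\,dz$ near $x$, acts on $W$ by
$$\sum_a\operatorname{Res}f_a(z)\,Y(w_a,z)\,dz.$$
Let $W_{\rm out}$ be the space of these operators. Then $H_X(W)=W/W_{\rm out}W$.

In this section $W=W(k)$ and $\Phi=\Phi_{V^k}$. Changes of coordinate act on $W$ through $L_1\otimes V^k$. For $k+h\ne0,-1$, this action comes from the coset conformal vector.

*Lemma* 4.2. — *The map $\Phi$ vanishes on $\Theta\otimes W_{\rm out}W$.*

Let $u\in\Theta$, and let $P$ be a bundle trivialized over $\operatorname{Spec}\mathcal O$. By the proof of lemma 3.1, $H^0(\widehat{\mathcal M},\mathcal L)=\Theta\otimes L_1$. Evaluating $u\otimes v$ at $P$ gives an $\mathfrak a_P$-invariant form $\phi:L_1\to\mathcal L_P$. Let $\psi:V^k\to V^k/\mathfrak a_PV^k$ be the projection. The value of $\Phi(u\otimes w)$ at $P$ is $(\phi\otimes\psi)(w)$.

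Let $\mathcal V^P$ be the vertex algebra bundle of $L_1\otimes V^k$, twisted by $P$. The map $\phi\otimes\psi$ is invariant under $\mathfrak a_P\oplus\mathfrak a_P$. Since the currents generate $L_1\otimes V^k$, it is invariant under all of $H^0(X^*,\mathcal V^P\otimes\omega)$. This is the comparison between the Lie algebra and vertex algebra definitions of conformal blocks ([F-B], §§9.3 and 9.5).

The group $G(\mathcal O)$ fixes $W$ pointwise. So the subbundle of $\mathcal V^P$ defined by $W$ is the untwisted bundle $\mathcal W$, and $\phi\otimes\psi$ vanishes on $W_{\rm out}W$. This holds for every $P$, and proposition 1.5 gives the lemma. ∎

Taylor expansion at $x$ embeds $B$ in $B_x$. Let $J\subset\mathbf C[B_x]=\operatorname{gr}W$ be the ideal of $B$.

*Lemma* 4.3. — *Every element of $J$ of degree $j$ is the symbol of an element of $F_jW\cap W_{\rm out}W$.*

By Serre duality, $J$ is generated by the functions
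$$\lambda_f(\varphi)=\operatorname{Res}f\,p_i(\varphi),\qquad f\in H^0(X^*,\omega^{1-d_i}).$$
By corollary 2.2 there is an element $w_i\in F_{d_i}W$ of weight $d_i$ whose symbol is $p_i(\varphi(0))$. As $X^*$ is affine, $w_i\otimes f$ lifts to a section of $\mathcal W\otimes\omega$ of weight $\le d_i$. The corresponding operator is
$$\xi=\operatorname{Res}f(z)\,Y(w_i,z)\,dz+\sum_a\operatorname{Res}f_a(z)\,Y(w_a',z)\,dz,$$
where the $w'_a$ have weight $<d_i$, and so belong to $F_{d_i-1}W$.

The modes of an element of $F_dW$ raise the filtration by at most $d$. On symbols, $Y(w_i,z)$ acts as multiplication by the series $p_i(\varphi(z))$. Hence, for $v\in F_{j-d_i}W$ with symbol $\sigma$, the element $\xi v$ lies in $F_jW$ and has symbol $\lambda_f\sigma$. By corollary 2.2, every $\sigma\in\mathbf C[B_x]$ of degree $j-d_i$ occurs. ∎

(4.4) *Proof of Theorem A.* The map $\Phi$ is surjective by proposition 3.5 a), and it factors through $\Theta\otimes H_X(W)$ by lemma 4.2.

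Let $\zeta\in\Theta\otimes F_jW$. Write its symbol as $\sum u_a\otimes\sigma_a$, where $(u_a)$ is a basis of $\Theta$. The symbol of order $j$ of $\Phi(\zeta)$ is the section
$$(P,\varphi)\longmapsto\sum_au_a(P)\,\sigma_a\bigl(p_1(\varphi),\dots,p_r(\varphi)\bigr)$$
of $\mathcal L$ over $T^*\mathcal M$. Suppose that this section is zero. By (1.2 c), we have $\sum u_a(P)\,\sigma_a|_B=0$ for general $P$. The $u_a$ are linearly independent, so every $\sigma_a$ lies in $J$. Together with proposition 3.5 a), this proves that the space of symbols is $\Theta\otimes\mathbf C[B]$.

Now assume $\Phi(\zeta)=0$. By lemma 4.3 we can subtract from $\zeta$ an element of $\Theta\otimes W_{\rm out}W$ so as to land in $\Theta\otimes F_{j-1}W$. The difference is still in $\ker\Phi$. Induction on $j$ gives $\ker\Phi=\Theta\otimes W_{\rm out}W$. ∎

*Example* 4.5. — Let $G=SL_2$ and $k\ne-2,-3$. The symbol of the coset conformal vector is a nonzero multiple of the Casimir polynomial. By corollary 2.2, $W(k)$ is therefore the universal Virasoro vertex algebra of central charge
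$$c=1-\frac6{(k+2)(k+3)}.$$
So Theorem A describes the Virasoro coinvariants for every $c\ne1$.

## 5. The minimal models

(5.1) Let $k+h=p/q$, with $p\ge h$ and $q\ge1$ coprime, and let $L_k$ be the simple quotient of $V^k$. Let $\theta$ be the highest root. We use two results.

a) The maximal submodule of $V^k$ is generated by a singular vector of $\mathfrak g$-weight $\nu=(p-h+1)\theta$ and conformal weight $(p-h+1)q$ [K-W].

b) The vertex algebra $C(L_k)$ is the minimal model $W_{p,p+q}$, that is, the simple W-algebra of level $-h+p/(p+q)$ ([A-C-L], Main Theorem 1).

Let $R_\nu$ be the irreducible $G$-module of highest weight $\nu$, and put $\mathcal E=\mathcal E(R_\nu)$. By a) we have an exact sequence
$$V^k(R_\nu)\to V^k\to L_k\to0.\tag{5.2}$$
Its first arrow induces a map of left $\mathcal D_k$-modules $\mathcal D_k\otimes\mathcal E\to\mathcal D_k$. This map is composition with a differential operator
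$$\mathcal S:\mathcal L^k\to\mathcal L^k\otimes\mathcal E^*$$
of order at most $(p-h+1)q$.

(5.3) *Proof of Theorem B.* Since $k+h+1>0$, proposition 2.3 applies to (5.2). It gives an exact sequence
$$C(V^k(R_\nu))\to W(k)\to W_{p,p+q}\to0.$$
Sections over the affine curve $X^*$ lift from the bundle of $W_{p,p+q}$ to that of $W(k)$. Therefore $H_X(W_{p,p+q})$ is the cokernel of $C(V^k(R_\nu))\to H_X(W(k))$.

Functoriality of $\Phi$ gives a commutative square
$$\begin{array}{ccc}
\Theta\otimes C(V^k(R_\nu))&\longrightarrow&\Theta\otimes H_X(W(k))\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\operatorname{Diff}(\mathcal L^k\otimes\mathcal E^*,\mathcal L^{k+1})&\xrightarrow{\ \circ\,\mathcal S\ }&\operatorname{Diff}(\mathcal L^k,\mathcal L^{k+1}).
\end{array}$$
The left vertical arrow is surjective by proposition 3.5 b). The right one is bijective by Theorem A. Hence the two horizontal arrows have isomorphic cokernels. ∎

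*Example* 5.4. — For $G=SL_2$ we obtain all the Virasoro minimal models, with central charges $1-6q^2/\bigl(p(p+q)\bigr)$.

For the Ising model, $(p,q)=(3,1)$. The operators go from $\mathcal L$ to $\mathcal L^2$, and the singular vector is $(e_\theta z^{-1})^2\cdot1$. So $\mathcal S$ takes second derivatives along the lines of Hecke modifications at $x$.

For the Lee–Yang model, $(p,q)=(2,3)$. The operators go from $\mathcal L^{-4/3}$ to $\mathcal L^{-1/3}$, and $\mathcal E$ is the universal adjoint bundle at $x$.
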